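\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Fbar}{\overline{\bbF}_p}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
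\renewcommand{\labelenumi}{(\Alph{enumi})}
\numberwithin{equation}{section}

\title{Irreducibility of Dynamical Modular Curves in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an admissible graph $G$, Doyle's curve $X_1(G)$ parametrizes quadratic polynomials with marked preperiodic points arranged according to $G$. It is known to be irreducible in characteristic zero. We prove that it is geometrically irreducible in every characteristic $p>2^{5\ell+27}$, where $\ell$ counts only the periodic vertices of $G$. If $G$ is generated by periodic points, then $p>4^\ell$ suffices. In particular, the $N$th dynatomic polynomial of $x^2+t$ is absolutely irreducible modulo every prime $p>4^N$. We also show that the characteristic zero theorem fails in every odd characteristic: some of the curves are reducible, and the Galois representation on preperiodic points has image of infinite index.
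\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic different from $2$, and let $f(x)=f_t(x):=x^2+t\in k(t)[x]$. We write $f^n$ for the $n$th iterate of $f$. A point $\alpha$ is \textbf{preperiodic} if $f^{M+N}(\alpha)=f^M(\alpha)$ for some $M\ge0$ and $N\ge1$. The minimal such $M$ and $N$ are its \textbf{preperiod} and \textbf{eventual period}. The points with these invariants are the roots of the \textbf{dynatomic polynomial} $\Phi_{M,N}\in\bbZ[x,t]$, where
\[
\Phi_{0,N}=\Phi_N:=\prod_{n\mid N}\bigl(f^n(x)-x\bigr)^{\mu(N/n)},\qquad
\Phi_{M,N}:=\frac{\Phi_N(f^M(x),t)}{\Phi_N(f^{M-1}(x),t)}\quad(M\ge1).
\]

A configuration of several preperiodic points is recorded by an \emph{admissible} directed graph $G$. Doyle \cite{doyle} constructed a curve $X_1(G)$ that parametrizes such configurations; we recall both notions in \S\ref{sec:graphs}. Building on work of Bousch \cite{bousch} and Morton \cite{morton}, he proved the following.

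\begin{thm}[{Doyle \cite[Thms. 1.7 and 1.8]{doyle}}]\label{thm:doyle}
For every admissible graph $G$, the curve $X_1(G)$ is irreducible over every field of characteristic zero. Every permutation of the preperiodic points of $f_t$ that commutes with $f_t$ is induced by the absolute Galois group of $\bbC(t)$.
\end{thm}

The classical modular curve of level $N$ stays irreducible in every characteristic not dividing $N$. Much less is known about the dynamical curves, even those with one marked periodic point, and the survey \cite{trends} lists the determination of their primes of irreducible reduction as an open problem. Morton \cite{morton} proved that $\Phi_N$ is absolutely irreducible modulo the odd primes not dividing a certain discriminant. Doyle, Krieger, Obus, Pries, Rubinstein-Salzedo, and West \cite[Thms. B--D]{dkoprw} weakened this hypothesis to $p\nmid 2N$ and $p^2\nmid D_{N,N}$, where $D_{N,N}$ is the discriminant of the polynomial whose roots are the primitive parabolic parameters of period $N$.

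The a priori bounds for the exceptional primes that come from these discriminants, or from effective versions of Ostrowski's theorem \cite{ruppert}, are doubly exponential in $N$. For $\Phi_{M,N}$ the general bounds also grow with $M$. Doyle and Poonen \cite[\S2]{dp} report experiments suggesting that every $\Phi_{M,N}$ is irreducible in every odd characteristic, and they note that this is unproved.

Our main result gives a singly exponential bound that does not involve the preperiods.

\begin{thm}\label{thm:main}
Let $G$ be an admissible graph with $\ell$ periodic vertices, and let $p$ be an odd prime. The curve $X_1(G)$ is geometrically irreducible in characteristic $p$ in each of the following cases:
\begin{enumerate}
\item $G$ is generated by periodic points and $p>4^\ell$;
\item $G$ is arbitrary and $p>2^{5\ell+27}$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:dynatomic}
If $p>4^N$, then $\Phi_N$ is irreducible over $\Fbar$. If $p>2^{5N+27}$, then $\Phi_{M,N}$ is irreducible over $\Fbar$ for all $M\ge0$.
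\end{cor}

Uniformity in the preperiod also lets us compute an infinite Galois group.

\begin{cor}\label{cor:galois}
Let $p>2^{10\cdot 2^N+27}$, and let $L$ be generated over $\Fbar(t)$ by all preperiodic points of $f_t$ of eventual period at most $N$. Then $\Gal(L/\Fbar(t))$ is the group of all permutations of these points that commute with $f_t$.
\end{cor}

One might hope to remove the lower bound on $p$ from Theorem~\ref{thm:main}. Our second theorem shows that this cannot be done for any odd prime.

\begin{thm}\label{thm:failure}
Let $p$ be an odd prime and $r\ge3$. Let $G$ be the admissible graph generated by all points of periods $p^2,p^3,\ldots,p^r$. Then $X_1(G)$ has at least $p^{r-2}$ irreducible components over $\Fbar$. Consequently, the absolute Galois group of $\Fbar(t)$ induces a subgroup of infinite index in the automorphism group of the graph of preperiodic points of $f_t$.
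\end{thm}

Thus both assertions of Theorem~\ref{thm:doyle} are false in every odd characteristic. We do not claim that the bounds in Theorem~\ref{thm:main} are sharp, and we do not settle the irreducibility of $\Phi_N$ itself for $3\le p<4^N$.

\begin{rem}
The proof of Theorem~\ref{thm:main}(A) follows the pattern of the rationality criteria of Borel--Dwork and P\'olya--Bertrandias \cite{dwork,amice}, with an auxiliary function constructed as by Fekete and Szeg\H{o} \cite{fs}. For an earlier use of $p$-adic analytic continuation in the reduction theory of covers, see Zannier \cite{zannier}. The proof of (B) uses the ramification criterion for iterated quadratic extensions that goes back to Odoni and Stoll \cite{odoni,stoll}, together with differentiation in the manner of Mason \cite{mason}. Hindes and Jones \cite{hj} have used differential methods to produce primitive prime divisors in orbits in characteristic $p$.
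\end{rem}

The article is organized as follows. Section~\ref{sec:curves} sets up the curves in odd characteristic. We prove part (A) of Theorem~\ref{thm:main} in \S\ref{sec:periodic}, and part (B) and the corollaries in \S\ref{sec:general}. Theorem~\ref{thm:failure} is proved in \S\ref{sec:galois}.

\section{Dynamical modular curves in odd characteristic}\label{sec:curves}

From now on $k$ is algebraically closed, of characteristic different from $2$. For $m\ge1$ we put $a_m:=f_t^m(0)\in\bbZ[t]$, a monic polynomial of degree $2^{m-1}$.

We use the following standard facts about the Mandelbrot set $\calM$ \cite{dh,milnor}. It is compact and connected, its complement is connected, and it contains $1/4$. If $c\in\calM$, then every point with bounded orbit under $f_c$ has absolute value at most $2$. If $c\notin\calM$, then every cycle of $f_c$ in $\bbC$ is repelling.

\subsection{Periodic points near infinity}

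Let $V$ be a set of cardinality $\ell\ge1$ with a permutation $\pi$. Consider the system
\begin{equation}\label{eq:system}
x_v^2+t-x_{\pi v}=0\qquad(v\in V).
\end{equation}
For a cycle $C$ of $\pi$, let $\lambda_C:=\prod_{v\in C}2x_v$ be its multiplier. The Jacobian determinant of \eqref{eq:system} with respect to the $x_v$ is
\[
J:=\prod_C(\lambda_C-1).
\]
To obtain expansions with integer coefficients, put $t=(1-s^2)/4$ and $x_v=z_v+(1+s)/2$. Then \eqref{eq:system} becomes $z_v^2+(1+s)z_v=z_{\pi v}$. Let $B$ be the quotient of $\bbZ[s][z_v:v\in V]$ by these relations. Note that $J\in B$. Set
\[
\Sigma:=\{0,1\}^V,\qquad \calA:=\bbZ((1/s))^\Sigma .
\]
The \textbf{degree} of $h=(h^\sigma)\in\calA$ is the largest degree in $s$ of a component, and its coefficients are vectors in $\bbZ^\Sigma$. A subscript $\le d$ denotes the elements of degree at most $d$. The next lemma is an integral form of the symbolic description of periodic points in \cite{morton}.

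\begin{lem}\label{lem:infinity}
For each $\sigma\in\Sigma$ there is a solution $z^\sigma\in\bbZ((1/s))^V$ with $z_v^\sigma=-\sigma_vs+O(1)$.
\begin{enumerate}
\item Over $k(t)$, the system \eqref{eq:system} has exactly $2^\ell$ solutions, given by the $z^\sigma$.
\item The ring $B$ is free of rank $2^\ell$ over $\bbZ[s]$. Evaluation at the $z^\sigma$ embeds $B$ in $\calA$, and $B\cap p\calA=pB$ for every prime $p$.
\item For $d\ge\ell$, the group $B_{\le d}$ is finitely generated, and every vector in $\bbZ^\Sigma$ is the coefficient of $s^d$ in some element of $B_{\le d}$.
\item Every component of $J$ is $\pm s^\ell+O(s^{\ell-1})$.
\end{enumerate}
\end{lem}

\begin{proof}
Substituting $z_v=-sy_v$ gives $y_v^2-y_v=(y_v-y_{\pi v})/s$. Modulo $1/s$, each $\sigma\in\Sigma$ is a solution with Jacobian $\pm1$, so it lifts to $\bbZ[[1/s]]$ by Hensel's lemma.

The monomials $z_I:=\prod_{v\in I}z_v$, for $I\subseteq V$, span $B$ over $\bbZ[s]$. The element $z_I$ has degree $|I|$ and leading coefficient $(-1)^{|I|}(\prod_{v\in I}\sigma_v)_\sigma$. These $2^\ell$ vectors form a basis of $\bbZ^\Sigma$. Hence $\deg\sum h_Iz_I=\max(\deg h_I+|I|)$ for polynomials $h_I(s)$, both over $\bbZ$ and over any field. This gives (A), (B), and (C). Part (D) follows from $2x_v^\sigma=(1-2\sigma_v)s+O(1)$.
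\end{proof}

We write $\Tr:\calA\to\bbZ((1/s))$ for the sum of the components. On $B$ it is the trace of $B$ over $\bbZ[s]$, so $\Tr(B)\subseteq\bbZ[s]$.

\subsection{Admissible graphs}\label{sec:graphs}

Let $D(N):=\deg_x\Phi_N$. Lemma~\ref{lem:infinity}, applied to a single cycle, shows that $f^N(x)-x$ is separable over $k(t)$. So $f_t$ has $D(N)/N$ cycles of length $N$. The critical point $0$ is not preperiodic. Therefore the directed graph $\G$ of preperiodic points of $f_t$ in $k(t)^{\mathrm{sep}}$, with edges $\alpha\to f(\alpha)$, is the same in all characteristics different from $2$. It consists of the cycles together with, for each periodic point $x$, a complete infinite binary tree rooted at $-x$.

A finite directed graph $G$ is \textbf{admissible} if all out-degrees are $1$, all in-degrees are $0$ or $2$, and $G$ has at most $D(N)/N$ cycles of each length $N$. It is \textbf{generated by periodic points} if every vertex has preperiod at most $1$. Let $\Emb(G)$ be the set of graph embeddings $G\hookrightarrow\G$.

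The curve $X_1(G)$ of \cite[\S2]{doyle} is the smooth projective, possibly disconnected, cover of the $t$-line whose geometric generic fiber is the Galois set $\Emb(G)$. This description makes sense over $k$. The irreducible components of $X_1(G)$ correspond to the orbits of $\Gal(k(t)^{\mathrm{sep}}/k(t))$ on $\Emb(G)$. In characteristic $p$ it is enough to treat $k=\Fbar$.

Given a nonempty admissible graph $G$, we always take $V$ to be its set of periodic vertices and $\pi$ to be the permutation defined by its edges. If $G$ is generated by periodic points, then $\Emb(G)$ is the set of solutions of \eqref{eq:system} with pairwise distinct coordinates $x_v$.

\subsection{The Jacobian}

We shall use the following classical form of the Euler--Jacobi formula several times.

\begin{lem}\label{lem:bezout}
Let $A$ be a ring, and let $F_1,\ldots,F_r\in A[X_1,\ldots,X_r]$ have Jacobian determinant $\Delta$.
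\begin{enumerate}
\item There are finitely many $b_i,b_i^*\in A[X_1,\ldots,X_r]$ such that, for any common zeros $Q,Q'$ of $F_1,\ldots,F_r$ in a field over $A$, the sum $\sum_ib_i(Q)b_i^*(Q')$ equals $\Delta(Q)$ if $Q=Q'$ and equals $0$ otherwise.
\item Suppose $A$ is a Dedekind domain with fraction field $K$. If $Q$ is a common zero whose coordinates are integral over $A$ and separable over $K$, then $\Delta(Q)$ lies in the different of $K(Q)/K$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $F_i(X)-F_i(Y)=\sum_jM_{ij}(X,Y)(X_j-Y_j)$, and expand $\det M=\sum_ib_i(X)b_i^*(Y)$. The matrix $M(Q,Q)$ is the Jacobian matrix, and $M(Q,Q')$ annihilates $Q-Q'$. This proves (A).

For $\alpha\in K(Q)$, summing over the conjugates of $Q$ gives $\Delta(Q)\alpha=\sum_ib_i(Q)\Tr_{K(Q)/K}(b_i^*(Q)\alpha)$. The right side is integral when $\alpha$ lies in the inverse different, which proves (B).
\end{proof}

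Let $e\in\calA$ be the indicator function of a subset of $\Sigma$. Part (A), applied to the relations defining $B$, gives $b_i,b_i^*\in B$ such that
\begin{equation}\label{eq:euler}
Jeh=\sum_ib_i\Tr(ehb_i^*)\qquad\text{for all }h\in B\otimes\bbQ.
\end{equation}

\section{Graphs generated by periodic points}\label{sec:periodic}

By Lemma~\ref{lem:infinity}, the absolute Galois groups of $\Fbar(s)$ and of $\bbC(s)$ both act on $\Sigma$. We compare their orbits.

\begin{prop}\label{prop:lift}
Let $p>4^\ell$. If $S\subseteq\Sigma$ is Galois stable over $\Fbar(s)$, then it is Galois stable over $\bbC(s)$.
\end{prop}

Fix such $p$ and $S$, and let $e\in\calA$ be the indicator function of $S$. Define a linear form $\Lambda$ on $B_\bbR:=B\otimes\bbR$ by
\[
\Lambda(h):=\text{the coefficient of $s^{-1}$ in }\Tr(eh).
\]
We show that $\Lambda$ takes integer values on the ring $\calL:=B[J^2/p]$, and that $\calL$ contains an element that is small near the Mandelbrot set. Together these facts will force $\Lambda$ to vanish on a large ideal.

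\subsection{Integrality}

\begin{lem}\label{lem:integral}
We have $\Lambda(\calL)\subseteq\bbZ$.
\end{lem}

\begin{proof}
For $h\in B$, the reduction of $\Tr(eh)$ modulo $p$ lies in $\Fbar(s)$, because $S$ is stable. It is also integral over $\Fbar[s]$, so it lies in $\bbF_p[s]$. By \eqref{eq:euler}, $Je\in B+p\calA$.

Put $\varepsilon:=2e-1$, so that $\varepsilon^2=1$, and choose $U\in B$ with $J\varepsilon\equiv U\pmod{p\calA}$. By Lemma~\ref{lem:infinity}, $U^2=J^2+pW$ for some $W\in B$, and $J$ is a unit of $\calA$. We claim that for $j\ge1$,
\[
\varepsilon\equiv\frac UJ\sum_{i=0}^{j-1}\binom{-1/2}{i}\Bigl(\frac{pW}{J^2}\Bigr)^i\pmod{p^j\calA}.
\]
Indeed, both sides have square $1$ modulo $p^j$. They also agree modulo $p$, so their sum is invertible modulo $p^j$.

It follows that $J^{2j}e\in B+p^j\calA$. Since $\Tr(B)\subseteq\bbZ[s]$, we conclude that $\Lambda(J^{2j}h)\in p^j\bbZ$ for all $h\in B$.
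\end{proof}

\subsection{A function of small norm}

Let $\calM':=\{s\in\bbC:(1-s^2)/4\in\calM\}$. Since $\calM$ contains the branch value $1/4$, the compact set $\calM'$ is connected and its complement in the Riemann sphere is simply connected. For $s\notin\calM'$, the Jacobian $J$ is nonzero at every solution of \eqref{eq:system}. So the series $z^\sigma$, which converge for large $|s|$, extend holomorphically to $\bbC\setminus\calM'$.

Choose $\rho$ with $2<\rho<p^{1/(2\ell)}$. This is the only use of the hypothesis $p>4^\ell$. Choose $i$ with $3\cdot2^{2^i}\le\rho^{2^i}$. The polynomial
\[
P(s):=(-4)^{2^{i-1}}a_i\bigl((1-s^2)/4\bigr)
\]
is monic of degree $2^i$ and satisfies $|P|\le2\cdot2^{2^i}$ on $\calM'$. We may therefore fix a smooth Jordan curve $\gamma$ surrounding $\calM'$ on which $|P|\le\rho^{2^i}$. Multiplying powers of $P$ by powers $s^j$ with $j<2^i$, we obtain for each $d\ge 0$ a monic real polynomial $P_d$ of degree $d$ with $\sup_\gamma|P_d|=O(\rho^d)$.

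For $h\in B_\bbR$, put $\|h\|:=\max_\sigma\sup_\gamma|h^\sigma|$. This norm is submultiplicative, and Cauchy's formula gives
\begin{equation}\label{eq:cauchy}
|\Lambda(h)|=O(\|h\|).
\end{equation}

\begin{lem}\label{lem:small}
There is an element $q\in\calL$ with $\|q\|<1$ all of whose components have the same positive degree.
\end{lem}

\begin{proof}
For $d\ge\ell$, put $j(d):=\lfloor(d-\ell)/(2\ell)\rfloor$ and $\kappa_d:=p^{-j(d)}$. Lemma~\ref{lem:infinity} has two consequences.
\begin{itemize}
\item[(i)] Every vector in $\kappa_d\bbZ^\Sigma$ is the coefficient of $s^d$ in an element of $\calL_{\le d}$. Such an element can be found in $(J^2/p)^{j(d)}B_{\le d-2\ell j(d)}$.
\item[(ii)] Every vector in $[0,\kappa_d]^\Sigma$ is the coefficient of $s^d$ in an element of $(B_\bbR)_{\le d}$ of norm at most $\eta_d:=C\kappa_d\rho^d$, with $C$ independent of $d$. Such an element can be found in $P_{d-\ell}\cdot(B_\bbR)_{\le\ell}$.
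\end{itemize}
The choice of $\rho$ makes $\sum\eta_d$ converge. Fix $d_0\ge\ell$ with $\sum_{d>d_0}\eta_d\le1/8$.

Let $d\ge d_0$ and $h\in(B_\bbR)_{\le d}$. By subtracting elements of types (i) and (ii), we can remove the coefficients of $s^d,s^{d-1},\ldots,s^{d_0+1}$ one at a time. So $h$ is within $1/8$ of $\calL_{\le d}+(B_\bbR)_{\le d_0}$. The quotient $(B_\bbR)_{\le d_0}/B_{\le d_0}$ is compact. Hence there is a finite set $\calF\subset B_\bbR$, \emph{independent of $d$}, such that every $h\in(B_\bbR)_{\le d}$ is within $1/4$ of $\calL_{\le d}+\calF$.

Now take $d>d_0$ with $|\calF|\eta_d<1/2$. Choose $u$ as in (i) and $\tilde u$ as in (ii), both with leading coefficient $(\kappa_d,\ldots,\kappa_d)$. The elements $j(u-\tilde u)$, for $0\le j\le|\calF|$, have degree at most $d-1$. By the pigeonhole principle, there are $1\le j\le|\calF|$ and $u'\in\calL_{\le d-1}$ with $\|j(u-\tilde u)-u'\|\le1/2$. Then $q:=ju-u'$ satisfies $\|q\|\le1/2+j\eta_d<1$, and each of its components has degree $d$.
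\end{proof}

\subsection{Irreducibility}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Let $q$ be as in Lemma~\ref{lem:small}, of degree $d$. For $h\in B$, the numbers $\Lambda(q^jh)$ are integers by Lemma~\ref{lem:integral}, and they tend to zero by \eqref{eq:cauchy}. So they vanish for large $j$.

Put $B_\bbQ:=B\otimes\bbQ$. By Lemma~\ref{lem:infinity}(C), any element of $B_\bbQ$ of degree greater than $d+\ell$ has the same leading term as a multiple of $q$. Therefore the finitely generated group $B_{\le d+\ell}$ generates $B_\bbQ$ as a $\bbQ[q]$-module. It follows that $\Lambda(q^jB_\bbQ)=0$ for some $j$.

Multiplying by powers of $s$, we see that $\Tr(eq^jh)\in\bbQ[s]$ for every $h\in B$. By \eqref{eq:euler}, $Jq^je\in B_\bbQ$. No component of $Jq^j$ is zero, so $S$ is the set of solutions at which this element of $B_\bbQ$ does not vanish. Such a set is Galois stable over $\bbC(s)$.
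\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(A)]
We may assume $\ell\ge1$. Let $\Sigma_0$ and $\Sigma_p$ be the subsets of $\Sigma$ corresponding to $\Emb(G)$ in characteristics $0$ and $p$. Coordinates that are distinct modulo $p$ are distinct, so $\Sigma_p\subseteq\Sigma_0$.

Let $S\subseteq\Sigma_p$ be a Galois orbit over $\Fbar(t)$. By Proposition~\ref{prop:lift}, $S$ is stable over $\bbC(s)$. It is also stable under the substitution $s\mapsto-s$, which acts on $\Sigma$ by $\sigma\mapsto1-\sigma$ in both characteristics. Hence $S$ is stable over $\bbC(t)$. Theorem~\ref{thm:doyle} now gives $S=\Sigma_0$, and so $S=\Sigma_p$.
\end{proof}

\section{Arbitrary admissible graphs}\label{sec:general}

Throughout this section $G$ is a nonempty admissible graph, $p>2^{5\ell+27}$, and $k=\Fbar$. Fix a solution $(x_v)$ of \eqref{eq:system} over $k(t)$ with distinct coordinates, and let $K:=k(t)(x_v:v\in V)$. By Theorem~\ref{thm:main}(A), all such solutions are conjugate over $k(t)$. We shall show that the trees rooted at the points $-x_v$ have the largest possible Galois group over $K$.

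\subsection{Good places}

A place of $K$ is \textbf{finite} if $t$ is regular there. The $x_v$ are regular at all finite places.

\begin{defn}
Let $v\in V$ and $m\ge1$. A finite place $P$ of $K$ is \textbf{good} for $(v,m)$ if $\ord_P(a_m+x_v)=1$, $x_v(P)\ne0$, and the values $x_u(P)$, for $u\in V$, are pairwise distinct.
\end{defn}

\begin{lem}\label{lem:unit}
If $P$ is good for $(v,m)$, then $a_j+x_u$ is a unit at $P$ for all $(u,j)\ne(v,m)$ with $j\ge1$.
\end{lem}

\begin{proof}
Evaluate everything at $P$. The map $f$ is injective on periodic points, and $x_v\ne-x_v$. So $a_m=-x_v$ is not periodic, although its image is. In particular $0$ is not periodic, and no $x_u$ vanishes. If $a_j=-x_u$, then $a_j$ is likewise a nonperiodic point with periodic image. The orbit of $0$ contains only one such point, so $j=m$. Then $x_u=x_v$, and so $u=v$.
\end{proof}

\begin{lem}\label{lem:distinct}
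Let $Q$ be a solution of \eqref{eq:system} in a discrete valuation ring, with distinct coordinates $x_u$, and let $\overline Q$ be its reduction. Suppose that at most one cycle $C$ has $\lambda_C(\overline Q)=1$, and that the coordinates indexed by that cycle remain distinct in $\overline Q$. Then all the coordinates $\overline x_u$ are distinct.
\end{lem}

\begin{proof}
If two distinct roots of $f^n(x)-x$ have the same reduction, then $(f^n)'=1$ at that reduction. Hence the coordinates within each cycle remain distinct, and the period of $\overline x_u$ is the length of the cycle containing $u$. An equality $\overline x_u=\overline x_w$ with $u\ne w$ would therefore involve two different cycles of the same length, and both would have multiplier $1$.
\end{proof}

We produce good places by reduction from characteristic zero when $m$ is small, and by a direct argument in characteristic $p$ when $m$ is large.

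\subsection{Small preperiods}

We need the following form of the transversality theorem of Douady and Hubbard, stated in \cite[Lem. 3.3]{dp}: for $m,n\ge1$, the polynomial $\Phi_n(-a_m(t),t)$ has $2^{m-1}D(n)$ complex roots, all simple.

\begin{prop}\label{prop:small}
If $2^m\le12\ell+36$, then there is a good place for $(v,m)$ for every $v\in V$.
\end{prop}

\begin{proof}
Let $C_0$ be the cycle containing $v$, and let $n$ be its length. The polynomial $\Phi_n(0,t)$ has degree $D(n)/2$, so $\Phi_n(-a_m(t),t)$ has a complex root $c$ with $a_m(c)\ne0$. Since $a_{m+n}(c)+a_m(c)=0$, the number $c$ is an algebraic integer, and all its conjugates lie in $\calM$.

The multipliers of the cycles of $f_c$ are algebraic integers divisible by $2$, so none is a root of unity. Thus the periodic points of $f_c$ are all simple, and $-a_m(c)$ has exact period $n$. We can therefore choose a solution $Q$ of \eqref{eq:system} with $t=c$, with distinct coordinates $x_u$, and with $x_v=-a_m(c)$.

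Adjoin the equation $a_m(t)+x_v=0$ to \eqref{eq:system}. The Jacobian determinant of the enlarged system, with respect to the $x_u$ and $t$, is
\[
\Theta=\bigl((\lambda_{C_0}-1)a_m'-\delta\bigr)\prod_{C\ne C_0}(\lambda_C-1),
\qquad\text{where }\ \delta:=\sum_{j=0}^{n-1}\prod_{i=1}^j2x_{\pi^{-i}v}.
\]
Along the branch of \eqref{eq:system} through $Q$ we have $\Theta=J\cdot d(a_m+x_v)/dt$. So $\Theta(Q)\ne0$, because $c$ is a simple root. The polynomial
\[
\Xi:=x_v\prod_{r\mid n,\ r\text{ prime}}(x_v-x_{\pi^{n/r}v})
\]
is also nonzero at $Q$.

At every conjugate of $Q$ we have $|x_u|\le2$ and $|a_j|\le2$. It follows that $|a_m'|\le(4^m-1)/3$, $|\delta|\le(4^n-1)/3$, and $|\Xi|\le2n^2$. There are at most $2^j/j$ cycles of length $j$, so $\prod_C(1+4^{-|C|})\le\exp(\sum_j2^{-j}/j)=2$. Hence
\[
|\Theta|\le\frac{4^m}3\prod_C(4^{|C|}+1)\le\frac23\,4^{\ell+m},
\]
and therefore
\[
|\Theta^2\Xi|<\ell^2\,16^{\ell+m}\le\ell^2(12\ell+36)^4\,16^\ell<2^{5\ell+27}<p.
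\]
For the third inequality, note that $\ell^2(12\ell+36)^42^{-\ell}$ is largest at $\ell=7$, where it is less than $8\cdot10^7$.

Taking norms, we see that $p$ does not divide $(\Theta^2\Xi)(Q)$ in the ring of integers of $\bbQ(Q)$. So there is a prime $\frakp\mid p$, of ramification index $e_\frakp$, with $\ord_\frakp(\Theta^2\Xi)(Q)<e_\frakp$. On the other hand, Lemma~\ref{lem:bezout}(B) gives $\ord_\frakp\Theta(Q)\ge e_\frakp-1$. This forces $e_\frakp=1$, and so $\Theta$ and $\Xi$ are both nonzero at the reduction $\overline Q$ of $Q$ modulo $\frakp$.

Since $\Xi(\overline Q)\ne0$, the point $\overline x_v$ is nonzero and has exact period $n$. Since $\Theta(\overline Q)\ne0$, we have $\lambda_C(\overline Q)\ne1$ for $C\ne C_0$. By Lemma~\ref{lem:distinct}, all the $\overline x_u$ are distinct.

The condition $\Theta(\overline Q)\ne0$ also shows that the curve \eqref{eq:system} over $k$ is smooth at $\overline Q$, with local parameter $a_m+x_v$. The component through $\overline Q$ is finite over the $t$-line and has generically distinct coordinates. Its function field is therefore $K$, and $\overline Q$ defines a good place.
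\end{proof}

\subsection{Large preperiods}

\begin{prop}\label{prop:large}
If $2^m>12\ell+36$, then there is a good place for $(v,m)$ for every $v\in V$.
\end{prop}

\begin{proof}
A prime denotes the derivation $d/dt$ of $K$. Set
\[
y:=a_{m-2},\qquad w:=y^2+t,\qquad b:=t+x_v,\qquad g:=w^2+b,\qquad g_0:=t^2+b,
\]
so that $g=a_m+x_v$ and $g_0=a_2+x_v$. Define
\[
L:=2w'b-wb',\qquad L_0:=2b-tb',\qquad E:=L^2g_0-L_0^2g.
\]
Direct computation gives
\begin{equation}\label{eq:identities}
wL=g'b-gb',\qquad L=L_0+y(4y'b-yb'),\qquad g=g_0+y^2(y^2+2t).
\end{equation}

In each expansion at infinity, $x_v$ has degree $1/2$ in $t$, and differentiation lowers degrees by at least $1$. So $L_0=t+2x_v-tx_v'$ has degree $1$, and in particular $L_0\ne0$. If $E=0$, then $gg_0$ is a square in $K$. This is impossible: Proposition~\ref{prop:small} supplies a good place for $(v,2)$, and $gg_0$ has order $1$ there by Lemma~\ref{lem:unit}. Thus $E\ne0$.

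For $h\in K^\times$, put
\[
Z(h):=\frac1{[K:k(t)]}\sum_{P\text{ finite}}\ord_Ph.
\]
This is the average of the degrees in $t$ of the expansions of $h$ at infinity. Those of $L$ have degree at most $\deg w=2^{m-2}$. Hence
\begin{equation}\label{eq:degrees}
Z(E)\le2^{m-1}+2,\quad Z(g)=2^{m-1},\quad Z(y)=2^{m-3},\quad Z(g_0)=2,\quad Z(J)=\tfrac\ell2,\quad Z(x_v)=\tfrac12.
\end{equation}

Fix a finite place $P$, write $\ord=\ord_P$, and let $d_P:=\ord(dt)$ be the different exponent. Lemma~\ref{lem:bezout}(B) gives $d_P\le\ord J$. For $h$ regular at $P$ we have $\ord h'\ge\max(\ord h-1,0)-d_P$. In particular, $L$ and $L_0$ have order at least $-d_P$. We claim that also
\[
\ord L\ge\ord g-1-d_P.
\]
If $\ord g\le\ord b$, this follows from the definition of $L$. Otherwise $\ord b=2\ord w$, and it follows from the first identity in \eqref{eq:identities}.

Let $\epsilon_P$ be $1$ if $\ord g=1$, and $0$ otherwise. The two bounds for $L$ give $\ord L^2\ge\ord g-\epsilon_P-2d_P$, and so
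\[
\ord E\ge\ord g-\epsilon_P-2d_P.
\]
The last two identities in \eqref{eq:identities} give
\[
\ord E\ge\ord y-2d_P\qquad\text{and}\qquad\min(\ord g,\ord y)\le\ord g_0.
\]
Combining these three inequalities, we obtain
\[
\ord E\ge\ord g+\ord y-\ord g_0-2\ord J-\epsilon_P.
\]
Now sum over all finite $P$ and apply \eqref{eq:degrees}. The result is
\[
\frac1{[K:k(t)]}\sum_P\epsilon_P\ \ge\ 2^{m-3}-\ell-4\ >\ \frac{\ell+1}2=Z(Jx_v).
\]
So $g$ has a simple zero at which $Jx_v$ does not vanish. This place is good by Lemma~\ref{lem:distinct}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(B)}

For $m\ge0$, let $T_{v,m}:=f^{-m}(-x_v)$, and let $K_m$ be generated over $K$ by all the sets $T_{v,m}$. Thus $K_0=K$.

\begin{prop}\label{prop:trees}
For every $m$, the group $\Gal(K_m/K)$ is the full product of the automorphism groups of the $\ell$ binary trees of depth $m$ rooted at the points $-x_v$.
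\end{prop}

\begin{proof}
We use induction on $m$. The field $K_m$ is obtained from $K_{m-1}$ by adjoining $\sqrt{\beta-t}$ for all $\beta\in\bigcup_vT_{v,m-1}$. It suffices to show that these $\ell2^{m-1}$ elements $\beta-t$ are independent modulo squares. They are regular at all finite places, and for every $j\ge1$,
\begin{equation}\label{eq:norm}
\prod_{\beta\in T_{u,j-1}}(t-\beta)=a_j+x_u.
\end{equation}

Fix $v$, and let $P$ be a good place for $(v,m)$, which exists by Propositions~\ref{prop:small} and~\ref{prop:large}. By Lemma~\ref{lem:unit} and \eqref{eq:norm}, the field $K_{m-1}$ is built from $K$ by successively adjoining square roots of units above $P$. So it is unramified over $P$.

Now apply \eqref{eq:norm} with $j=m$ at a place of $K_{m-1}$ above $P$. It shows that $\beta-t$ has order $1$ for exactly one $\beta\in T_{v,m-1}$, and is a unit for every other $\beta\in\bigcup_uT_{u,m-1}$. By induction, $\Gal(K_{m-1}/K)$ is transitive on $T_{v,m-1}$. Hence every $\beta\in T_{v,m-1}$ is singled out in this way by some place. Since $v$ was arbitrary, independence follows.
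\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(B)]
Take two elements of $\Emb(G)$. By part (A), after applying Galois automorphisms we may assume that both send each $v\in V$ to $x_v$. They then differ by automorphisms of the trees rooted at the $-x_v$, truncated at some finite depth. By Proposition~\ref{prop:trees}, they are conjugate over $K$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:dynatomic} and~\ref{cor:galois}]
For the first, let $G$ be the smallest admissible graph containing a vertex of preperiod $M$ and eventual period $N$. Then $\ell=N$. The polynomial $\Phi_{M,N}$ is monic and separable in $x$, and its roots are the images of that vertex under $\Emb(G)$. Theorem~\ref{thm:main} shows that they are conjugate.

For the second, let $G\subset\G$ consist of all points of eventual period at most $N$ and preperiod at most $M$, where $M\ge1$. Then $\ell<2^{N+1}$ and $\Emb(G)=\Aut(G)$. By Theorem~\ref{thm:main}(B), the Galois group induces all of $\Aut(G)$. Now let $M\to\infty$.
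\end{proof}

\section{The preperiodic Galois representation in characteristic $p$}\label{sec:galois}

We begin with a small example, which shows that $X_1(G)$ can be reducible even when $p$ divides no cycle length of $G$.

\begin{ex}
Let $\alpha,\tilde\alpha$ be the fixed points of $f_t$, let $\{\beta,\tilde\beta\}$ be its $2$-cycle, and suppose $f(y)=-\alpha$ and $f(\tilde y)=-\tilde\alpha$. These six points and their negatives form an admissible graph $G$ with $\ell=4$. We have
\[
(y\tilde y)^2=t^2+2t,\qquad(\alpha-\tilde\alpha)^2(\beta-\tilde\beta)^2=16t^2+8t-3.
\]
In characteristic $3$ these agree, so $y\tilde y=\pm(\alpha-\tilde\alpha)(\beta-\tilde\beta)$. The sign is constant on Galois orbits in $\Emb(G)$, and it changes when $y$ is replaced by $-y$. So $X_1(G)$ is reducible in characteristic $3$.
\end{ex}

Now fix an odd prime $p$, and let $n=p^r$ with $r\ge1$. Choose a function $\chi$ from the points of period $n$ to $\bbZ/p\bbZ$ such that $\chi\circ f=\chi+1$, and choose a point $x_C$ in each $n$-cycle $C$. For a permutation $\tau$ of these points that commutes with $f$, put
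\[
\psi_r(\tau):=\sum_C\bigl(\chi(\tau x_C)-\chi(x_C)\bigr).
\]
This does not depend on the choices, and $\psi_r$ is a homomorphism. It is surjective, since it takes the value $1$ on the rotation of a single cycle. We regard $\psi_r$ as a Galois character, and we first compute it in characteristic zero.

Let $\omega:=e^{2\pi i/p}$. For $j$ prime to $p$, let $j^*\in\{1,\ldots,p-1\}$ be its inverse modulo $p$. With $s^2=1-4t$ as before, define
\[
H(w):=\prod_{j=1}^{p-1}(w-\omega^j)^{j^*},\qquad
E_r(s):=H\bigl((1+s)^{p^{r-1}}\bigr)\,H\bigl((1-s)^{p^{r-1}}\bigr).
\]

\begin{lem}\label{lem:kummer}
Over $\bbC(s)$, the character $\psi_r$ is the Kummer character of $E_r$. That is, $\tau(E_r^{1/p})=\omega^{\psi_r(\tau)}E_r^{1/p}$ for every Galois automorphism $\tau$.
\end{lem}

\begin{proof}
It suffices to show that $\psi_r(\tau)\equiv\ord_{s_0}E_r\pmod p$ when $\tau$ is the monodromy along a small positive loop around a point $s_0\in\bbC$. Each point of period $n$ has a limit as $s\to s_0$, and $\tau$ preserves these limits. A limit that is not a fixed point has period divisible by $p$. On the cycles with such limits we may choose $\chi$ to depend only on the limit, so these cycles contribute nothing to $\psi_r(\tau)$.

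The two fixed points have multipliers $1+s$ and $1-s$. A fixed point can be a limit of points of period $n$ only if its multiplier $\mu_0$ at $s_0$ is a primitive $n$th root of unity \cite[Thm. 4.5]{silverman}. The values $s_0$ at which a multiplier is such a root of unity are exactly the zeros of $E_r$. At each of them only one of the two multipliers has absolute value $1$. If $\mu_0=e^{2\pi ij/n}$, then $\ord_{s_0}E_r=j^*$.

In this case, move the fixed point to the origin, so that the map becomes $F(z)=\mu z+z^2$ with $\mu=1\pm s$. At $\mu=\mu_0$ the attracting petals form cycles of length $n$, and each such cycle attracts the critical point \cite[\S10]{milnor}. So there are exactly $n$ petals. Hence $(F^n(z)-z)/z$ vanishes to order $n$ in $z$ when $\mu=\mu_0$, and it equals $\mu^n-1$ when $z=0$. Its zero set near $(z,\mu)=(0,\mu_0)$ therefore has the form
\[
\mu-\mu_0=\kappa z^n+O(z^{n+1}),\qquad \kappa\ne0.
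\]
To first order, $\tau$ multiplies these $n$ roots by $e^{2\pi i/n}$, while $F$ multiplies them by $e^{2\pi ij/n}$. So they form one cycle, on which $\tau^j=F$. It follows that $\psi_r(\tau)=j^*$.
\end{proof}

\begin{prop}\label{prop:relation}
As characters of the absolute Galois group of $\Fbar(t)$, we have $\psi_2=\psi_3=\psi_4=\cdots$.
\end{prop}

\begin{proof}
Identify $\bbC$ with $\bbC_p$ as a field, and let $\Omega$ be the completion of $\bbC_p(s)$ for the Gauss norm. Its residue field is $\Fbar(s)$. Write $\overline\psi_r\in H^1(\Fbar(s),\bbZ/p\bbZ)$ for the character in characteristic $p$. The polynomial $f^n(x)-x$ has separable reduction. So the class of $\psi_r$ over $\Omega$ is the image of $\overline\psi_r$ under the injective inflation map
\[
H^1(\Fbar(s),\bbZ/p\bbZ)\longrightarrow H^1(\Omega,\bbZ/p\bbZ).
\]

Let $r\ge2$. From $(1\pm s)^p\equiv1\pm s^p\pmod p$ we get $(1\pm s)^{p^r}\equiv(1\pm s^p)^{p^{r-1}}\pmod{p^r}$. Hence
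\[
E_{r+1}(s)\equiv E_r(s^p)\pmod{p^2}.
\]
Both sides have Gauss norm $1$. Since $p$ is odd, Hensel's lemma shows that every unit congruent to $1$ modulo $p^2$ is a $p$th power in $\Omega$. So the two sides have the same Kummer class.

By Lemma~\ref{lem:kummer}, it follows that $\psi_{r+1}$ is the image of $\psi_r$ under the isometric $\bbC_p$-endomorphism $s\mapsto s^p$ of $\Omega$. Therefore $\overline\psi_{r+1}$ is the image of $\overline\psi_r$ under the endomorphism $s\mapsto s^p$ of $\Fbar(s)$.

The character $\overline\psi_r$ is defined already over $\bbF_p(s)$, so it is the Artin--Schreier class of some $A\in\bbF_p(s)$. Its image is the class of $A(s^p)=A(s)^p$, which is the same class. Thus $\psi_{r+1}=\psi_r$ over $\Fbar(s)$. Since $[\Fbar(s):\Fbar(t)]=2$ is prime to $p$, the equality also holds over $\Fbar(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:failure}]
Here $\Emb(G)=\Aut(G)$, so the number of components of $X_1(G)$ is the index of the Galois image in $\Aut(G)$. The homomorphism
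\[
(\psi_2,\ldots,\psi_r):\Aut(G)\longrightarrow(\bbZ/p\bbZ)^{r-1}
\]
is surjective. By Proposition~\ref{prop:relation}, it sends the Galois image into the diagonal. So the index is at least $p^{r-2}$. The restriction map $\Aut(\G)\to\Aut(G)$ is surjective and $r$ is arbitrary, so the Galois image has infinite index in $\Aut(\G)$.
\end{proof}

All the reducible curves above involve several cycles, so they do not contradict the experiments of Doyle and Poonen on $\Phi_{M,N}$. We end with a question suggested by these examples.

\begin{ques}
Let $p\ge5$. Is $X_1(G)$ geometrically irreducible in characteristic $p$ whenever $p$ divides no cycle length of $G$?
\end{ques}

\end{document}
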